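\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[textwidth=16cm,textheight=22cm,centering]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}{\bf Remark}
\numberwithin{equation}{section}

\newcommand{\bF}{\mathbf{F}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\vo}{\mathfrak{o}}
\newcommand{\vp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\fL}{\mathfrak{L}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\Nr}{\mathrm{Nr}}
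\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Mat}{\mathrm{Mat}}
\newcommand{\Mt}{\mathrm{M}}
\newcommand{\Dt}{\mathrm{D}}
\newcommand{\Zeta}{\mathrm{Z}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\Cond}{\mathbf{C}}
\newcommand{\id}{\mathbf{1}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator*{\Res}{Res}

\title{A sub-Weyl bound for $L$-functions of Hilbert modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that $L(\tfrac12,f)\leq\Nr(\fN)^{1/6-\delta}$, with a fixed $\delta>0$, for all holomorphic Hilbert newforms $f$ of bounded weight, trivial character and level $\fN=(q^4)$ over the fields of a suitable infinite tower of totally real fields. Over a fixed field, including $\Q$, we go below $\Nr(\fN)^{1/6}$ by a factor $\exp(-c\log\Nr(\fN)/\log\log\Nr(\fN))$ for infinitely many levels. The proof combines an amplified Motohashi formula with a bound for the fourth moment of Hecke $L$-functions along cosets which is uniform in the base field.
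\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and Main Results}

\subsection{Background}
Let $\bF$ be a number field with ring of adeles $\A$, and let $\pi$ be a cuspidal representation of $\PGL_2(\A)$ with analytic conductor $\Cond(\pi)$. The Weyl bound is the estimate
\begin{equation}\label{eq:Weyl}
L(\tfrac12,\pi)\ll_{\epsilon,\bF}\Cond(\pi)^{1/6+\epsilon}.
\end{equation}
In the level aspect it has been reached in the following cases, among others:
\begin{itemize}
\item for self-dual twists over $\Q$, by Conrey and Iwaniec \cite{CI00} and by Petrow and Young \cite{PY20,PY23}, with extensions to number fields by Nelson \cite{Ne19} and by Balkanova, Frolenkov and Wu \cite{BFW};
\item for spherical Hilbert forms with conductor exponents $2$ or $4$, supercuspidal components of exponent $4$ being excluded, by Wu and Xi \cite{WX};
\item for all forms of odd square level over $\Q$, by Hu, Petrow and Young \cite{HPY};
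\item for all forms whose level is the cube of a prime ideal, by Yang \cite{Ya26}.
\end{itemize}
Exponents below $1/6$ are known for the Riemann zeta function (see \cite{Bo17}), for Dirichlet characters of high prime power modulus \cite{Mi16}, and for a fixed modular form in the $t$-aspect \cite{HMSS}. In these results only a character varies. When the form itself varies, the proofs of \eqref{eq:Weyl} end with a dual moment which is already bounded as strongly as the Lindel\"of hypothesis predicts. Further progress is therefore expected to require cancellation in that moment; see \cite[\S1.3]{Ya26}. To our knowledge, no sequence of levels $\fN$ was known for which all newforms satisfy $L(\frac12,\pi)=o(\Nr(\fN)^{1/6})$.

\subsection{Main result}
Fix $k\geq2$. For a totally real field $\bF$ with ring of integers $\vo$, let $\mathcal{H}_k(\bF,\fN)$ be the set of cuspidal representations of $\PGL_2(\A)$ generated by holomorphic Hilbert newforms of level $\fN$ with all weights at most $k$. We cross the Weyl barrier for such families.

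\begin{theorem}\label{Main}
There exist $\delta>0$, a square-free integer $q>1$ and an infinite tower $\bF_0\subsetneq\bF_1\subsetneq\cdots$ of totally real fields with constant root discriminant, such that for every $j$ and every $\pi\in\mathcal{H}_k(\bF_j,\fN)$ with $\fN=q^4\vo$ we have
$$L(\tfrac12,\pi)\leq\Nr(\fN)^{1/6-\delta}.$$
\end{theorem}

\begin{remark}
The theorem is unconditional and has no implied constant, and $\Nr(\fN)=q^{4[\bF_j:\Q]}$ tends to infinity with $j$. Since $\Nr(\fN)\leq\Cond(\pi)$, the bound is sub-Weyl in the full conductor, discriminant included. All local components of conductor exponent $4$ are allowed, supercuspidal or not. The families are non-empty, as they contain the base changes of the weight two newforms of level $q^4$ over $\Q$, but $\pi$ is not assumed to be a base change.
\end{remark}

Over a fixed field the same method gives a smaller saving. We write $\fD$ for the different and $\omega(\fq)$ for the number of prime ideals dividing $\fq$.

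\begin{theorem}\label{Fixed}
Let $\bF$ be totally real. Let $\fq$ be a square-free ideal, prime to $2\fD$, with a prime factor of norm at least $\Nr(\fq)^{17/18}$, and put $\fN=\fq^4$. Then every $\pi\in\mathcal{H}_k(\bF,\fN)$ satisfies
$$L(\tfrac12,\pi)\ll_{\bF,k}\Nr(\fN)^{1/6}\,(\log\Nr(\fN))^{O_{\bF,k}(1)}\,2^{-\omega(\fq)/366}.$$
\end{theorem}

For $\bF=\Q$, take for $\fq$ the product of the first few odd primes and one large prime. We obtain an absolute $c>0$ and infinitely many $N$ such that all newforms of level $N$, trivial character and weight at most $k$ satisfy
$$L(\tfrac12,f)\leq N^{1/6}\exp\Big(-c\frac{\log N}{\log\log N}\Big).$$

\begin{remark}
We do not obtain a power saving over a fixed field. The growth of the degree is essential in Theorem \ref{Main}, and our $\delta$ is very small.
\end{remark}

Theorem \ref{Main} follows from an inequality valid for all totally real fields. Let $d$ and $D$ be the degree and the discriminant of $\bF$. For an ideal $\fq$ put
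\begin{equation}\label{eq:E}
\eps=\big(4+d^{-1}\log\Nr(\fq)\big)^{-1},\qquad \cE=D\eps^{-d}.
\end{equation}

\begin{theorem}\label{MainBis}
There is a constant $A$, depending only on $k$, with the following property. Let $\bF$ be totally real, and let $\fq=\fq_1\fq_2\neq\vo$ and $\fl$ be ideals such that
\begin{itemize}
\item $\fq\fl$ is square-free and prime to $2\fD$,
\item $\Nr(\fq_2)\geq\Nr(\fq_1\fl)^{32}$.
\end{itemize}
Then for $\fN=\fq^4$ and every $\pi\in\mathcal{H}_k(\bF,\fN)$ we have
$$L(\tfrac12,\pi)^3\leq\cE^A\,\Nr(\fN)^{1/2}\Big\{(\tfrac23)^{\omega(\fl)}+\Nr(\fl)^{64}A^{\omega(\fq_2)}2^{-\omega(\fq_1)/2}\Big\}.$$
\end{theorem}

\subsection{Structure of this paper}
Section \ref{sec:prelim} collects estimates which are uniform in the field, and Section \ref{sec:Motohashi} recalls Wu's version \cite{Wu22} of Motohashi's formula \cite{Mo93}. The test functions are studied in Section \ref{sec:local}. In Section \ref{sec:coset}, which does not use Motohashi's formula, we bound a fourth moment along cosets. The three theorems are proved in Section \ref{sec:proof}.

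\subsection{The size of the dual weights}
We prove no cancellation in the dual moment. The saving comes from the fact that its weights are not of constant size. At a prime of norm $p$ dividing $\fq$, the dual weight is a function on about $p^2$ characters with mean square at most $1+O(p^{-1})$, and it vanishes on about half of them. Its mean absolute value is therefore at most $2^{-1/2}+O(p^{-1})$.

Such a constant is normally lost in a factor $\Nr(\fN)^\epsilon$. To keep it at every prime of $\fq_1$, we need a bound for the fourth moment along cosets which loses nothing at these primes. Petrow and Young \cite{PY23} used a coset bound to control the few characters at which the dual weight is large. Here it is used to profit from the many characters at which the weight is small, and the large factor $\fq_2$ makes it accessible. The dual moment then falls below the main term, and an amplifier supported on $\fl$ reduces the main term. Amplification was combined with Motohashi's formula earlier in \cite{BHKM}.

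Finally, a class field tower can split about $r^2$ primes while the logarithm of its root discriminant is about $r\log r$. This turns a constant gain per prime into a power saving. We borrow this idea from OpenAI's counterexample to the unit distance conjecture, as explained in \cite{ABG}.

\section{Notation and Uniform Estimates}\label{sec:prelim}

\subsection{Notation}
Throughout, $\bF$ is totally real. We use the standard character $\psi$ of $\bF\backslash\A$, the self-dual measures $\ud x_v$, and $\ud^\times x_v=\zeta_v(1)\ud x_v/|x_v|$, where $\zeta_v(s)=\pi^{-s/2}\Gamma(s/2)$ for real $v$. Put $\Lambda_\bF(s)=\prod_v\zeta_v(s)$. We embed $\R_{>0}$ in $\A^\times$ at one real place, so that $\A^\times=\R_{>0}\times\A^{(1)}$. The compact group $\bF^\times\backslash\A^{(1)}$ has volume $\zeta_\bF^*=\Res_{s=1}\zeta_\bF(s)$. On the group of unitary Hecke characters, $\ud\chi$ is the product of the counting measure on the dual of $\bF^\times\backslash\A^{(1)}$ with $\ud t/2\pi$.

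The group $\bK_\vp=\GL_2(\vo_\vp)$ has volume $1$, and $\SL_2(\A)$ carries the Tamagawa measure. Conductor exponents are denoted by $\fa(\cdot)$, and $\tau$, $\varphi$ are the divisor and Euler functions on ideals. The entries of a matrix are always named as in $x=\big(\begin{smallmatrix}x_1&x_2\\x_3&x_4\end{smallmatrix}\big)$.

\subsection{Negligible factors}
With $\eps$ and $\cE$ as in \eqref{eq:E}, we write
$$X\prec Y\quad\text{if}\quad |X|\leq\cE^AY\ \text{ for some $A$ depending only on $k$.}$$
Constants implied by $\ll$ and $O$ depend at most on $k$ unless indicated otherwise. As $\cE\geq4^d$, we have $C^d\prec1$ for any such constant $C$.

\begin{lemma}\label{lm:negligible}
We have $(\zeta_\bF^*)^{\pm1}\prec1$ and $\zeta_\bF(1+\eps)\prec1$, and $\Lambda_\bF(s)\prec1$ on the circles $|s|=\eps$ and $|s-1|=\eps$. If $\Nr(\fb)\leq\Nr(\fq)^3$, then
$$\Nr(\fb)^\eps\prec1,\qquad\prod_{\vp\mid\fb}\big(1+O(\Nr(\vp)^{-1})\big)\prec1.$$
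\end{lemma}

\begin{proof}
By the functional equation and the Phragm\'en--Lindel\"of principle, the entire function $s(s-1)D^{s/2}\Lambda_\bF(s)$ is at most $C^dD$ for $-1\leq\Re s\leq2$. This bounds $\Lambda_\bF(s)$ and $\zeta_\bF^*$ from above. The class number formula and the absolute lower bound for regulators \cite{Zi81} give $\zeta_\bF^*\gg D^{-1/2}$. The rest follows from $\zeta_\bF(1+\eps)\leq(1+1/\eps)^d$, $\Nr(\fq)^\eps\leq e^d$, and $1+x^{-1}\leq x^\eps(1+x^{-1-\eps})$ for $x\geq1$.
\end{proof}

\begin{lemma}\label{lm:lattice}
For an idele $b$ and an ideal $\fb$, put $X=|b|\Nr(\fb)$. Then
$$\sum_{\substack{m\in\bF^\times\\ mb_{\mathrm{fin}}\in\fb\widehat{\vo}}}\ \prod_{v\mid\infty}(1+|mb_v|)^{-3}\prec X^{-1}.$$
\end{lemma}

\begin{proof}
The vectors $(mb_v)_{v\mid\infty}$ are the non-zero points of a lattice in $\R^d$, and the product formula gives $\prod_v|mb_v|\geq X$. So a half-open cube of side $\min(1,X^{1/d})$ contains at most one lattice point. Hence the sum with exponent $-2$ in place of $-3$ is $\prec\max(1,X^{-1})$. It remains to use $\prod_v(1+|mb_v|)\geq\max(1,X)$.
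\end{proof}

\begin{lemma}\label{lm:adjoint}
For $\pi\in\mathcal{H}_k(\bF,\fq^4)$ we have $L(1,\pi,\Ad)\prec1$.
\end{lemma}

\begin{proof}
The completed adjoint $L$-function is entire of order one \cite{GJ78}, and its conductor is $(D\Nr(\fq))^{O(1)}$. It has no zeros in $\Re s>1$, so by the Hadamard product its modulus increases for real $s\geq1$. Thus $L(1,\pi,\Ad)\prec|L(1+\eps,\pi,\Ad)|$. The latter is at most $\zeta_\bF(1+\eps)^3$, because $\pi$ is tempered \cite{Bl06}.
\end{proof}

\section{Motohashi's Formula}\label{sec:Motohashi}

Let $S$ be a finite set of places containing the real places and no divisor of $\fD$. Let $\Psi=\otimes_v\Psi_v$ be a Schwartz function on $\Mat_2(\A)$ with $\Psi_v\in C_c^\infty(\GL_2(\R))$ for real $v$, and $\Psi_\vp=\id_{\Mat_2(\vo_\vp)}$ for $\vp\notin S$.

For a generic unitary representation $\pi_v$ of $\PGL_2(\bF_v)$, put
\begin{gather*}
\pi_v(\Psi_v)=\int_{\GL_2(\bF_v)}\Psi_v(g)|\det g|\,\pi_v(g)\,\ud g,\qquad \Zeta(K)=\int_{\bF_v^\times}K(y)\,\ud^\times y,\\
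h_v(\pi_v)=\sum_K\Zeta(\pi_v(\Psi_v)K)\overline{\Zeta(K)},
\end{gather*}
where $K$ runs over an orthonormal basis of the Kirillov model. For a unitary character $\chi_v$ and $0<\Re s<1$, put
$$\widetilde h_v(\chi_v,s)=\int_{(\bF_v^\times)^4}\Psi_v(x)\chi_v\Big(\frac{x_1x_4}{x_2x_3}\Big)|x_1x_4|^s|x_2x_3|^{1-s}\prod_i\ud^\times x_i.$$
At real places we set $H_v=h_v$ and $w_v(\chi_v)=\widetilde h_v(\chi_v,\frac12)$. At finite places we set
$$H_\vp(\pi_\vp)=h_\vp(\pi_\vp)\frac{L(1,\pi_\vp\times\pi_\vp)}{\zeta_\vp(2)L(\frac12,\pi_\vp)^3},\qquad w_\vp(\chi_\vp)=\frac{\widetilde h_\vp(\chi_\vp,\frac12)}{|L(\frac12,\chi_\vp)|^4}.$$
The normalizing factors are positive. By Tate's local theory, the function
$$P_v(s)=\frac{\widetilde h_v(1,s)}{\zeta_v(s)^2\zeta_v(1-s)^2}$$
is entire. The following is the main result of \cite{Wu22} for trivial characters, in the form given in \cite[Theorem 1.2]{BFW}; see also \cite[\S3]{WX}.

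\begin{theorem}[Wu]\label{thm:Motohashi}
We have $\Mt_3(\Psi)+\Dt_3(\Psi)=\Mt_4(\Psi)+\Dt_4(\Psi)$, where
\begin{align*}
\Mt_3(\Psi)&=c_\bF\sum_{\pi}\frac{L(\frac12,\pi)^3}{L(1,\pi,\Ad)}\prod_{v\in S}H_v(\pi_v)+c_\bF\int\frac{|L(\frac12,\chi)|^6}{|L(1,\chi^2)|^2}\prod_{v\in S}H_v(\pi(\chi_v,\chi_v^{-1}))\,\ud\chi,\\
\Mt_4(\Psi)&=\int|L(\tfrac12,\chi)|^4\prod_{v\in S}w_v(\chi_v)\,\ud\chi,\\
\Dt_4(\Psi)&=\Big(\Res_{s=1}-\Res_{s=0}\Big)\Lambda_\bF(s)^2\Lambda_\bF(1-s)^2\prod_{v\in S}P_v(s).
\end{align*}
Here $\pi$ and $\chi$ run over the cuspidal representations of $\PGL_2(\A)$ and the unitary Hecke characters unramified outside $S$. The term $\Dt_3(\Psi)$ is the residue at $s=\frac12$ of a meromorphic multiple of $\prod_{v\in S}h_v(\pi(|\cdot|^s,|\cdot|^{-s}))$.
\end{theorem}

The constant $c_\bF>0$ collects the normalizations of measures and the factors at the primes dividing $\fD$. It is $e^{O(d)}D^{O(1)}\zeta_\bF^*$, so $c_\bF^{\pm1}\prec1$. We shall also use that $L(\frac12,\pi)\geq0$ for every cuspidal $\pi$ on $\PGL_2(\A)$, by \cite{Gu96}.

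\section{Local Computations}\label{sec:local}

We omit the subscript of the place. At a finite place $\vp\nmid\fD$ we write $p=\Nr(\vp)$ and fix a uniformizer $\varpi$. For a character $\xi$ of $\vo^\times$, let $W(\xi)$ be the supremum of $|w(\chi)|$ over the unitary $\chi$ extending $\xi$. Let $\mathcal{C}$ be the union of the circles $|s|=\eps$ and $|s-1|=\eps$.

\subsection{Case 1: Real places}
\begin{lemma}\label{lm:real}
There is $\Psi\in C_c^\infty(\GL_2(\R))$, depending only on $k$, such that $H\geq0$ everywhere and $H\gg1$ on the discrete series of weight at most $k$. Moreover $w(\mathrm{sgn}^e|\cdot|^{it})\ll_B(1+|t|)^{-B}$ for all $B$, and $P(s)\ll1$ on $\mathcal{C}$.
\end{lemma}

\begin{proof}
Given $f\in C_c^\infty(\PGL_2(\R))$, choose $\Psi$ such that the integral of $\Psi(g)|\det g|$ over the centre is $f*f^*$. Then $H(\pi)=\sum_K|\Zeta(\pi(f)K)|^2\geq0$. Since $\Zeta$ is a non-zero continuous functional on smooth vectors, this is positive for finitely many given $\pi$ once $f$ is close to the Dirac mass. The decay of $w$ follows by partial integration in $x_1$, and $P$ is a fixed entire function.
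\end{proof}

\subsection{Case 2: $\fa(\pi)=4$}
Suppose that $p$ is odd, and let $\pi_0$ be a generic unitary representation of $\PGL_2$ with $\fa(\pi_0)=4$. Put $\bK(n)=1+\varpi^n\Mat_2(\vo)$ and $\psi_0(x)=\psi(x/\varpi)$. The characters of $\bK(1)/\bK(2)$ are $\theta_Y(1+\varpi X)=\psi_0(\tr YX)$ with $Y\in\Mat_2(\vo/\vp)$. Let $V$ be the space of $\bK(2)$-fixed vectors in $\pi_0$, and $V_Y$ its $\theta_Y$-eigenspace.

\begin{lemma}\label{lm:type}
There is $\Delta\in(\vo/\vp)^\times$ such that $V_Y$ is a line if $\tr Y=0$ and $\det Y=-\Delta$, and is zero otherwise. In particular $V$ is irreducible under $\bK$, of dimension $p(p\pm1)$.
\end{lemma}

\begin{proof}
If $\pi_0$ is not supercuspidal, then $\pi_0=\pi(\mu,\mu^{-1})$ with $\fa(\mu)=2$. So $V$ has dimension $p(p+1)$, and it contains $\theta_Y$ for some $Y=\diag(u,-u)\neq0$. The conjugacy class of $Y$ has $p(p+1)$ elements, which proves the claim.

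If $\pi_0$ is supercuspidal, it has depth one, and it is minimal because $p$ is odd and the central character is trivial. By \cite[\S\S13--15, 19]{BuH06} it is compactly induced from a representation $\sigma$ of $\bK$, extended to the centre. This $\sigma$ has dimension $p(p-1)$, and its restriction to $\bK(1)$ is the sum of the $\theta_Y$ over an elliptic conjugacy class of trace zero. No such $\theta_Y$ is trivial on $\big(\begin{smallmatrix}1&\vp\\0&1\end{smallmatrix}\big)$, so Mackey's formula gives $V=\sigma$.
\end{proof}

Let $e$ be the unit vector with Kirillov function $\id_{\varpi^{-2}\vo^\times}$. It is the translate of the newvector by $\diag(\varpi^2,1)$, so it is fixed by $\bK(2)$ and by the diagonal subgroup $T$ of $\bK$. We take
$$\Psi(x)=\dim V\cdot\overline{\beta(x)}\,\id_{\bK}(x),\qquad\beta(x)=\langle\pi_0(x)e,e\rangle.$$

\begin{proposition}\label{prop:ramified}
For this test function the following hold.
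\begin{enumerate}
\item We have $h\geq0$ and $h(\pi_0)\geq1$, and $h(\pi(|\cdot|^s,|\cdot|^{-s}))=0$ for all $s$.
\item We have $W(\xi)\ll1$, and $W(\xi)=0$ unless $\fa(\xi)\leq2$. Moreover
$$\sum_\xi W(\xi)\leq2^{-1/2}p^2\big(1+O(p^{-1})\big).$$
\item On $\mathcal{C}$ we have $|P(s)|\leq p^{2+4\eps}(1+O(p^{-1}))$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Schur orthogonality, $\pi(\Psi)$ is the orthogonal projection onto the span of the images of $e$ under the $\bK$-maps $V\to\pi$. So $h\geq0$, and $h(\pi_0)\geq|\Zeta(e)|^2=1$. An unramified principal series contains $\theta_Y$ only for nilpotent $Y$, hence does not contain $V$. This proves (1).

A $T$-fixed vector of $V$ has components only at the $p-1$ matrices $Y=\big(\begin{smallmatrix}0&a\\b&0\end{smallmatrix}\big)$ with $ab=\Delta$, and $T$ permutes these transitively. Thus $e$ spans $V^T$, and $e=\sum_Ye_Y$ with $\|e_Y\|^2=1/(p-1)$. For $x\in\bK$ and $X\in\Mat_2(\vo)$ we get
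\begin{equation}\label{eq:beta}
\beta(x+\varpi X)=\sum_Y\psi_0(\tr Yx^{-1}X)\beta_Y(x),\qquad|\beta_Y(x)|\leq\frac1{p-1},
\end{equation}
where $\beta_Y(x)=\langle\pi_0(x)e_Y,e\rangle$. The function $\Psi$ is unchanged when one entry is multiplied by an element of $1+\vp^2$, or of $1+\vp$ if that entry lies in $\vp$. Hence $w(\chi)=0$ for $\fa(\chi)>2$, and only matrices with four unit entries contribute for $\fa(\chi)=2$.

\emph{Characters with $\fa(\chi)=2$.} We use stationary phase, as Petrow and Young \cite{PY20} did for the principal series. Write $\chi(1+\varpi z)=\psi_0(uz)$ with $u\in(\vo/\vp)^\times$, and put $t=x_1x_4/(x_2x_3)$. When we average over $X$ in \eqref{eq:beta}, at most one $Y$ survives, namely the one with
$${}^t(Yx^{-1})\equiv u\begin{pmatrix}x_1^{-1}&-x_2^{-1}\\-x_3^{-1}&x_4^{-1}\end{pmatrix}\pmod\vp.$$
Taking determinants gives
\begin{equation}\label{eq:critical}
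\Delta t\equiv u^2(t-1)^2\pmod\vp.
\end{equation}
For each $u$ this has at most two solutions $t$, and each class of $t$ has measure $1/(p-1)$. Therefore $|w(\chi)|\leq2\dim V/(p-1)^2\ll1$.

Since $\Delta t$ must be a square, \eqref{eq:critical} has at most $p-1$ solutions $(u,t)$. They come in pairs $(u,t^{\pm1})$, which are distinct except for at most two values of $u$. So \eqref{eq:critical} is soluble for at most $(p+1)/2$ values of $u$. Hence $W(\xi)\neq0$ for at most $(p^2-1)/2$ characters $\xi$ of exponent $2$.

On $(\vo^\times)^4$ the bi-$T$-invariant function $\Psi$ depends only on $t$. Parseval's identity and Schur orthogonality give
$$\sum_{\fa(\xi)=2}W(\xi)^2\leq\int_{(\vo^\times)^4}|\Psi(x)|^2\prod_i\ud^\times x_i\leq\zeta_\vp(1)^4\dim V.$$
By Cauchy--Schwarz, these $\xi$ contribute at most $2^{-1/2}p^2(1+O(p^{-1}))$ to $\sum_\xi W(\xi)$.

\emph{Characters with $\fa(\chi)\leq1$.} If three entries of $x$ are units, we may average over their translates by $\vp$. Every term of \eqref{eq:beta} then disappears, because the invertible matrix $Yx^{-1}$ has at least two non-zero entries. There remain the regions $x_2,x_3\in\vp$ and $x_1,x_4\in\vp$.

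In the first region write $x_2=\varpi x_1y$ and $x_3=\varpi x_4z$. Then $\beta(x)=(p-1)^{-1}\sum_{ab=\Delta}\psi_0(az+by)$, and the contribution to $\widetilde h(\chi,s)$ is
$$\dim V\cdot\chi(\Delta\varpi^{-2})\,p^{2s-2}G(\chi,s)^2,\qquad G(\chi,s)=\int_\vo\psi_0(-y)\chi^{-1}(y)|y|^{1-s}\,\ud^\times y.$$
The Weyl element acts on $e$ by a sign. So the second region gives, up to sign, the same expression at $(\chi^{-1},1-s)$. The usual evaluation of Gauss sums shows that $G(\chi,\frac12)\ll p^{-1/2}$. Hence $W(\xi)\ll1$ for the $p-1$ characters with $\fa(\xi)\leq1$, and (2) follows.

Finally $G(1,s)=\zeta_\vp(1-s)(p^s-1)/(p-1)$, whence
$$P(s)=\frac{\dim V}{p^2(p-1)^2}\Big\{(p^s-1)^4\pm(p^{1-s}-1)^4\Big\}.$$
This implies (3).
\end{proof}

\subsection{Case 3: Hecke operators}
For $j\geq1$, let $p^{-j/2}\Psi(x)$ be the number of lattices $\fL\subset\vo^2$ of index $p^j$ which contain both rows of $x$. Let $\lambda_\pi$ denote the normalized Hecke eigenvalues.

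\begin{lemma}\label{lm:Hecke}
We have $H(\pi)=\lambda_\pi(\vp^j)$ for unramified $\pi$, and $H(\pi)=0$ otherwise. Moreover $W(\xi)=0$ unless $\fa(\xi)\leq j$, and
$$\sum_\xi W(\xi)\leq p^{15j},\qquad|P(s)|\leq(j+1)^{10}p^{-j/2+2\eps}\quad(s\in\mathcal{C}).$$
\end{lemma}

\begin{proof}
Writing $\fL=\vo^2\gamma_\fL$, we have $\Psi(x)=p^{j/2}\sum_\fL\id_{\Mat_2(\vo)}(x\gamma_\fL^{-1})$. Thus $\pi(\Psi)=\pi(\id_{\Mat_2(\vo)})\cdot p^{-j/2}\sum_\fL\pi(\gamma_\fL)$, which gives the first assertion. Next, $\Psi$ is periodic modulo $\vp^j$ and at most $2p^{3j/2}$. This gives the support of $W$, and a trivial estimate gives $W(\xi)\leq2^{12}p^{3j/2}$.

Each $\fL$ is uniquely of the form $\{(\varpi^ay,\varpi^bz):y,z\in\vo,\ y\equiv uz\bmod\vp^n\}$ with $a+b+n=j$ and $u\in(\vo/\vp^n)^\times$. We have
$$\int_{\substack{y,z\in\vo\\y\equiv uz\bmod\vp^n}}|y|^s|z|^{1-s}\,\ud^\times y\,\ud^\times z=p^{-n}\big(\zeta_\vp(s)\zeta_\vp(1-s)+n\zeta_\vp(1)\big).$$
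Applying this to both rows, we find
$$P(s)=p^{-j/2}\sum_{a+b+n=j}\frac{\varphi(\vp^n)}{p^n}\Big(1+\frac{n\zeta_\vp(1)}{\zeta_\vp(s)\zeta_\vp(1-s)}\Big)^2.$$
On $\mathcal{C}$ the bracket is at most $1+8jp^\eps\leq(j+1)^4p^\eps$ in modulus.
\end{proof}

\section{Bound for the Fourth Moment along Cosets}\label{sec:coset}

\subsection{Statement}
Let $\fr$ and $\fc$ be coprime ideals, prime to $\fD$, with $\Nr(\fr\fc)\leq\Nr(\fq)^3$. Let $\xi$ be a primitive character of $(\vo/\fr)^\times$. Denote by $\mathcal{X}(\xi,\fc)$ the set of unitary Hecke characters of conductor $\fr\fc$ whose restriction to $\prod_{\vp\mid\fr}\vo_\vp^\times$ is $\xi$. For real $v$ define $t_v$ by $\chi_v(x)=x^{it_v}$ for $x>0$.

\begin{proposition}\label{prop:coset}
For some absolute constant $B$ we have
$$\int_{\mathcal{X}(\xi,\fc)}|L(\tfrac12,\chi)|^4\prod_{v\mid\infty}(1+|t_v|)^{-B}\,\ud\chi\prec\mathcal{R}:=\Nr(\fc)+\tau(\fc)\Nr(\fc)^{3/4}\Nr(\fr)^4.$$
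\end{proposition}

The point is that the first term of $\mathcal{R}$ carries no factor such as $2^{\omega(\fr)}$.

We fix integers $n_v$ and restrict to the characters with $t_v\in[n_v,n_v+1)$ for all real $v$. In this section we allow $\prec$ to hide a factor $\prod_v(1+|n_v|)^{O(1)}$ with an absolute exponent. It suffices to prove that the integral of $|L(\frac12,\chi)|^4$ over these characters is $\prec\mathcal{R}$.

\subsection{Reduction to a sum over matrices}
Fix a smooth function $\phi_0\geq0$, not identically zero, supported in $[1,2]$. Define $\phi=\otimes_v\phi_v$ by
$$\phi_v(x)=\frac{\ud}{\ud x}\big(x^{1-in_v}\phi_0(x)\big)\quad(v\mid\infty),\qquad\phi_\vp=\chi_\vp^{-1}\id_{\vo_\vp^\times}\quad(\vp\mid\fr\fc),\qquad\phi_\vp=\id_{\vo_\vp}\quad(\vp\nmid\fr\fc).$$
At real places $\phi_v(0)=\widehat\phi_v(0)=0$, and the local Tate integral at $\frac12$ is $\gg1$ in modulus. So $L(\frac12,\chi)$ is $\prec$ the modulus of the global Tate integral, which has no polar terms. We split that integral at $y_0=\Nr(\fr\fc\fD)^{-1/2}$ and apply Poisson summation to the lower part. This gives
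\begin{equation}\label{eq:AFE}
L(\tfrac12,\chi)\prec\int_{y_0}^\infty\big(|S_\chi(y)|+|S'_\chi(y)|\big)y^{1/2}\frac{\ud y}{y},\qquad S_\chi(y)=\int_{\bF^\times\backslash\A^{(1)}}\sum_{\alpha\in\bF}\phi(\alpha ya)\chi(a)\,\ud^\times a,
\end{equation}
where $S'_\chi$ is defined in the same way with $\chi^{-1}$ for $\chi$, and with $\widehat\phi_v$ for $\phi_v$ at the real places. We shall prove that
\begin{equation}\label{eq:goal}
y^2\sum_\chi|S_\chi(y)|^4\prec y^{-2\eps}\mathcal{R}\qquad(y\geq y_0),
\end{equation}
the sum being over the restrictions of our characters to $\A^{(1)}$. At the real places the proof uses only $\phi_v(0)=0$ and finitely many Schwartz seminorms, so it applies to $S'_\chi$ as well. Each restriction comes from a set of $\chi$ of measure at most $1$. Hence \eqref{eq:AFE}, \eqref{eq:goal} and Minkowski's inequality imply Proposition \ref{prop:coset}.

Put $\vo_\fc=\prod_{\vp\mid\fc}\vo_\vp$, and let $\fL$ run over the lattices in $\vo_\fc^2$ with quotient isomorphic to $\vo/\fc$. Let $\Phi_\fL$ be the function on $\A^2$ equal to $\id_\fL$ at $\fc$ and to $\phi\otimes\overline\phi$ elsewhere. It does not depend on $\chi$. Put
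$$\Theta_\fL(a)=\int_{\bF^\times\backslash\A^{(1)}}\sum_{\alpha_1,\alpha_2\in\bF}\Phi_\fL(\alpha_1yza,\alpha_2yz)\,\ud^\times z.$$
For $u\in(\vo/\fc)^\times$ let $\fL_u$ be the lattice $ux_1\equiv x_2\bmod\fc$. As $\chi$ is primitive at $\fc$, the average of $\id_{\fL_u}\chi_\fc(u)$ over $u$ is $\varphi(\fc)^{-1}\phi_\fc\otimes\overline{\phi_\fc}$. Also $\Theta_{\fL_1}(au)=\Theta_{\fL_u}(a)$. It follows that
$$|S_\chi(y)|^2=\varphi(\fc)\int\Theta_{\fL_1}(a)\chi(a)\,\ud^\times a.$$
By Bessel's inequality and positivity,
$$\sum_\chi|S_\chi(y)|^4\leq\zeta_\bF^*\varphi(\fc)^2\int|\Theta_{\fL_1}|^2\leq\zeta_\bF^*\varphi(\fc)\sum_\fL\int|\Theta_\fL|^2.$$
Opening the square, we obtain
\begin{equation}\label{eq:matrices}
y^2\sum_\chi|S_\chi(y)|^4\prec\Nr(\fc)\int_{(\bF^\times\backslash\A^{(1)})^3}y^2\sum_{x\in\Mat_2(\bF)}\Phi(g^{-1}xh)\,\ud^\times z_1\,\ud^\times z_2\,\ud^\times a.
\end{equation}
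Here $g^{-1}=\diag(yz_1,yz_2)$ and $h=\diag(a,1)$, and $\Phi=\otimes_v\Phi_v$ is as follows:
\begin{itemize}
\item for $v\nmid\fc$, $\Phi_v(x)=\phi_v(x_1)\overline{\phi_v(x_2)\phi_v(x_3)}\phi_v(x_4)$;
\item for $\vp\mid\fc$, $\Phi_\vp(x)$ is the number of lattices $\fL_\vp$ containing both rows of $x$.
\end{itemize}
Only matrices with four non-zero entries contribute. We have $\Phi\prec\Phi^+$, where $\Phi^+_v$ is $(1+\|x\|)^{-10}$ at real places, $\Phi_\vp$ at $\vp\mid\fc$, and $\id_{\Mat_2(\vo_\vp)}$ elsewhere.

\subsection{Singular matrices}
\begin{lemma}\label{lm:singular}
The matrices with $\det x=0$ contribute $\prec y^{-2\eps}$ to the integral in \eqref{eq:matrices}.
\end{lemma}

\begin{proof}
The singular matrices with non-zero entries form one free orbit of $(\bF^\times)^3$, so the integral unfolds to $(\A^{(1)})^3$. The majorant $\Phi^+$ changes by a bounded factor when $z_1,z_2,a$ are multiplied by elements of $[1,2]\subset\R_{>0}$. With $\sigma=1+\eps$, the contribution is therefore
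$$\prec y^{2-2\sigma}\int_{(\A^\times)^3}\Phi^+\begin{pmatrix}z_1a&z_1\\z_2a&z_2\end{pmatrix}|z_1z_2a|^\sigma\,\ud^\times z_1\,\ud^\times z_2\,\ud^\times a.$$
This integral is an Euler product. Its real factors are $O(1)$. Its factor at $\vp\nmid\fc$ is at most
$$\zeta_\vp(\sigma)^2\int|a|^\sigma\max(1,|a|)^{-2\sigma}\,\ud^\times a\leq\zeta_\vp(\sigma)^4.$$
At $\vp\mid\fc$, a given primitive vector has annihilator $\vp^i$ modulo at most $\Nr(\vp)^i$ of the lattices $\fL_\vp$. So the previous bound is multiplied by at most $\sum_i\Nr(\vp)^{i(1-2\sigma)}\leq\zeta_\vp(\sigma)$. We conclude by Lemma \ref{lm:negligible}.
\end{proof}

\subsection{Invertible matrices}
Let $\rho_v$ be the density of the image of $\Phi_v(x)\ud x$ under the determinant, and put $\rho=\prod_v\rho_v$. Define $\rho^+$ from $\Phi^+$ in the same way. Put $b=\det(g^{-1}h)$, so that $|b|=y^2$, and $h_m=\diag(m,1)h$ for $m\in\bF^\times$. By the definition of the Tamagawa measure,
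\begin{equation}\label{eq:fibre}
y^2\int_{\SL_2(\A)}\Phi(g^{-1}sh_m)\,\ud s=\rho(mb),
\end{equation}
and likewise for $\Phi^+$. We record the local densities, writing $p=\Nr(\vp)$.
\begin{itemize}
\item At a real place, $\rho_v$ is continuous, and $\rho_v(m),\rho_v^+(m)\ll(1+|m|)^{-3}$. Also $\widehat\rho_v(t)\ll(1+t^2)^{-1}$, because $\det$ is a non-degenerate quadratic form in four variables. The implied constants are Schwartz seminorms of $\Phi_v$.
\item If $\vp\nmid\fr$, counting cosets of $\bK_\vp$ gives
$$\rho_\vp=\kappa_\vp\sum_{i\geq0}p^{-i}\id_{\vp^i\fc\vo_\vp},$$
where $0<\kappa_\vp\leq1$ for $\vp\nmid\fc$ and $0<\kappa_\vp\leq1+p^{-1}$ for $\vp\mid\fc$. The same formula holds for $\rho_\vp^+$ at all $\vp$.
\item If $\vp^n\,\|\,\fr$, then $\widehat\rho_\vp(t)$ is the squared modulus of a Gauss sum. It equals $(1-p^{-1})^2p^{-n}$ for $|t|=p^n$, and zero otherwise. Consequently
\begin{equation}\label{eq:Gauss}
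|\widehat\rho_\vp|\leq\widehat{\id_{\vp^n}},\qquad|\rho_\vp|\leq\id_{\vo_\vp}.
\end{equation}
\end{itemize}

We replace the sum over each determinant by its integral, following the counting arguments of \cite{DRS93,COU01}.

\begin{lemma}\label{lm:mixing}
Uniformly in $z_1,z_2,a$ and $y\geq y_0$,
$$y^2\sum_{x\in\GL_2(\bF)}\Phi(g^{-1}xh)-\sum_{m\in\bF^\times}\rho(mb)\prec y^{-2\eps}\tau(\fc)\Nr(\fc)^{-1/4}\Nr(\fr)^4.$$
\end{lemma}

\begin{proof}
By a parametrix for an elliptic operator, the Dirac mass on $\SL_2(\R)$ can be written as $\mathcal{D}u_0+u_1$, with $\mathcal{D}$ an invariant differential operator and $u_0,u_1$ continuous of compact support. At the finite places, $\Phi$ is bi-invariant under the principal congruence subgroup of level $\fr$ in $\SL_2(\widehat\vo)$. Hence $\Phi$ is a sum of $4^d$ functions of the form
$$\Phi_1(x)=\iint_{\SL_2(\A)^2}u(s_1)u'(s_2)\Phi'(s_1^{-1}xs_2)\,\ud s_1\,\ud s_2.$$
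Here $\Phi'\prec\Phi^+$ is obtained from $\Phi$ by differentiation at the real places. The functions $u,u'$ are products of fixed functions at the real places with the normalized characteristic function of the congruence subgroup. Their $L^1$-norms are $\prec1$ and their sup-norms are $\prec\Nr(\fr)^3$.

Fix $m$. With $\gamma$ running over $\SL_2(\bF)$, put
$$U(r)=\sum_\gamma u(g^{-1}\gamma rg),\qquad U'(r)=\sum_\gamma u'(h_m^{-1}\gamma rh_m).$$
A change of variables gives
\begin{equation}\label{eq:unfold}
\sum_\gamma\Phi_1(g^{-1}\gamma h_m)=\int_{\SL_2(\A)}\Phi'(g^{-1}sh_m)\int_{\SL_2(\bF)\backslash\SL_2(\A)}U(r)U'(rs)\,\ud r\,\ud s.
\end{equation}
Conjugation by $g$ or $h_m$ multiplies each entry by an idele of norm one. By Lemma \ref{lm:lattice}, applied to the entries of a quotient of two contributing $\gamma$, the sums defining $U(r)$ and $U'(r)$ have $\prec1$ non-zero terms. Thus $\|U\|_2^2\leq\|U\|_\infty\|U\|_1\prec\Nr(\fr)^3$, and likewise for $U'$.

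The mean values of $U$ and $U'$ contribute $\int\Phi_1(g^{-1}sh_m)\,\ud s$ to \eqref{eq:unfold}. By \eqref{eq:fibre}, this accounts for the term $\rho(mb)$.

For the rest, let $\Xi_\vp$ be the zonal spherical function of $\pi(|\cdot|_\vp^{1/4},|\cdot|_\vp^{-1/4})$. It satisfies $0<\Xi_\vp\leq1$ and $\Xi_\vp(\diag(\varpi^n,1))\leq(n+1)p^{-n/4}$. For $x\in\GL_2(\bF_\vp)$ let $E_x$ be the projection onto the vectors fixed by $x\SL_2(\vo_\vp)x^{-1}$. The bound $1/4$ towards the Ramanujan conjecture \cite{GJ78} implies that
$$\|E_xE_{x'}\|\leq\Xi_\vp(x^{-1}x')$$
on the orthogonal complement of the constants in $L^2(\SL_2(\bF)\backslash\SL_2(\A))$. For $\vp\mid\fc$, the functions $U$ and $U'(\cdot\,s)$ are fixed by $E_g$ and $E_{sh_m}$ respectively. Projections at different primes commute. So the remaining part of \eqref{eq:unfold} is
$$\prec\Nr(\fr)^3\int_{\SL_2(\A)}\Phi^+(g^{-1}sh_m)\prod_{\vp\mid\fc}\Xi_\vp(g^{-1}sh_m)\,\ud s.$$

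If $\vp^n\,\|\,\fc$, then $\Phi_\vp^+$ is a sum of characteristic functions of sets $\Mat_2(\vo_\vp)\gamma_\fL$ with $\gamma_\fL\in\bK_\vp\diag(\varpi^n,1)\bK_\vp$. The average of $\Xi_\vp(x\kappa\gamma_\fL)$ over $\kappa\in\SL_2(\vo_\vp)$ is $\Xi_\vp(x)\Xi_\vp(\gamma_\fL)$. We may therefore replace the product of the $\Xi_\vp$ by $\tau(\fc)\Nr(\fc)^{-1/4}$.

We now multiply by $y^2$, apply \eqref{eq:fibre} and sum over $m$. By the formulas for $\rho^+$ and Lemma \ref{lm:lattice},
$$\sum_{m\in\bF^\times}\rho^+(mb)\prec\sum_\fb\frac1{\Nr(\fb)}\cdot\frac1{y^2\Nr(\fc\fb)}\prec\Nr(\fr)\Big(\frac{y_0}y\Big)^2\leq\Nr(\fr)y^{-2\eps}.$$
This proves the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{prop:coset}}
In view of \eqref{eq:matrices} and Lemmas \ref{lm:singular} and \ref{lm:mixing}, the estimate \eqref{eq:goal} will follow from
\begin{equation}\label{eq:mainterm}
\sum_{m\in\bF^\times}\rho(mb)\prec y^{-2\eps}.
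\end{equation}
Taking absolute values here would lose a factor $2^{\omega(\fr)}$, so we majorize on the Fourier side. For an ideal $\fb$ prime to $\fr$, put
$$f_\fb=\prod_{v\mid\infty\fr}\rho_v\prod_{\vp\nmid\fr}\id_{\fc\fb\vo_\vp},\qquad f_\fb^+=\prod_{v\mid\infty}e^{-2\pi|\cdot|}\prod_\vp\id_{\fr\fc\fb\vo_\vp}.$$
Then $\rho=\kappa\sum_\fb\Nr(\fb)^{-1}f_\fb$ with a constant $\kappa\prec1$. The Fourier transform of $e^{-2\pi|x|}$ is $1/(\pi(1+t^2))$. Together with \eqref{eq:Gauss}, this shows that $\widehat{f_\fb}\prec\widehat{f_\fb^+}$. We apply Poisson summation to both functions, which their decay permits, and then Lemma \ref{lm:lattice}:
$$\sum_{m\in\bF}f_\fb(mb)\prec\sum_{m\in\bF}f_\fb^+(mb)\prec1+\frac1{y^2\Nr(\fr\fc\fb)}\prec1.$$
The last step uses $y\geq y_0$. The term $m=0$ on the left is $\prec1$. On the other hand, Lemma \ref{lm:lattice} applied directly bounds the sum over $m\neq0$ by $\prec(y^2\Nr(\fc\fb))^{-1}$. Therefore
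$$\sum_{m\in\bF^\times}\rho(mb)\prec\sum_\fb\frac1{\Nr(\fb)}\min\Big(1,\frac1{y^2\Nr(\fb)}\Big)\leq y^{-2\eps}\zeta_\bF(1+\eps).$$
This proves \eqref{eq:mainterm} and the proposition.\qed

\section{Proofs of the Main Theorems}\label{sec:proof}

Let $\fq=\fq_1\fq_2\neq\vo$ be square-free and prime to $2\fD$, and let $\pi\in\mathcal{H}_k(\bF,\fq^4)$.

\subsection{Choice of test functions}
For an ideal $\fn$ prime to $\fq\fD$, we define $\Psi^\fn$ as follows:
\begin{itemize}
\item at real places we take the function of Lemma \ref{lm:real};
\item at $\vp\mid\fq$ we take the function of Proposition \ref{prop:ramified} with $\pi_0=\pi_\vp$;
\item at $\vp^j\,\|\,\fn$ we take the function of Lemma \ref{lm:Hecke};
\item elsewhere we take $\id_{\Mat_2(\vo_\vp)}$.
\end{itemize}
There is then a non-negative measure $\mu$ on the generic automorphic spectrum, independent of $\fn$, such that
\begin{equation}\label{eq:mu}
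\Mt_3(\Psi^\fn)=\int\lambda_{\pi'}(\fn)\,\ud\mu(\pi'),\qquad L(\tfrac12,\pi)^3\prec\mu(\{\pi\}).
\end{equation}
The second assertion follows from Lemmas \ref{lm:negligible}, \ref{lm:adjoint} and \ref{lm:real}, since $H_\vp(\pi_\vp)^{-1}\leq1+O(\Nr(\vp)^{-1})$ for $\vp\mid\fq$.

\subsection{Bounding the twisted cubic moment}
\begin{proposition}\label{prop:twisted}
If $\Nr(\fq_2)\geq\Nr(\fq_1^2\fn)^8$, then for an absolute constant $C$,
$$\Mt_3(\Psi^\fn)\prec\Nr(\fq)^2\Big\{\frac{\tau(\fn)^{10}}{\Nr(\fn)^{1/2}}+\Nr(\fn)^{15}C^{\omega(\fq_2)}2^{-\omega(\fq_1)/2}\Big\}.$$
\end{proposition}

\begin{proof}
We apply Theorem \ref{thm:Motohashi}. By Proposition \ref{prop:ramified} (1), $\Dt_3(\Psi^\fn)=0$. We write the residues in $\Dt_4(\Psi^\fn)$ as integrals over $\mathcal{C}$. Lemma \ref{lm:negligible} and the bounds for $P_v$ in Section \ref{sec:local} then give the first term.

The characters in $\Mt_4(\Psi^\fn)$ have conductor dividing $\fq^2\fn$. We sort them into the sets $\mathcal{X}(\xi,\fc)$, where $\fc\mid\fq_2^2$ and $\xi$ has conductor $\fr\mid\fq_1^2\fn$. By hypothesis $\Nr(\fr)^4\leq\Nr(\fq_2)^{1/2}$, so $\mathcal{R}\leq2\cdot3^{\omega(\fq_2)}\Nr(\fq_2)^2$ in Proposition \ref{prop:coset}. At the primes of $\fq_2$ we use only $w_\vp\ll1$. Thus
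$$\Mt_4(\Psi^\fn)\prec C^{\omega(\fq_2)}\Nr(\fq_2)^2\prod_{\vp\mid\fq_1\fn}\ \sum_{\xi_\vp}W_\vp(\xi_\vp).$$
By Proposition \ref{prop:ramified} (2) and Lemmas \ref{lm:Hecke} and \ref{lm:negligible}, the product is $\prec2^{-\omega(\fq_1)/2}\Nr(\fq_1)^2\Nr(\fn)^{15}$.
\end{proof}

\subsection{Amplification}
Both amplifiers below rest on the relation $\lambda(\vp)^2-\lambda(\vp^2)=1$, as in \cite{DFI94}.

\begin{proof}[Proof of Theorem \ref{MainBis}]
For $\vp\mid\fl$ put $b_\vp=\sum_{j=0}^2\lambda_\pi(\vp^j)^2=\lambda_\pi(\vp)^4-\lambda_\pi(\vp)^2+2\geq7/4$, and
$$\mathcal{A}_\vp(\pi')=\Big(\frac1{b_\vp}\sum_{j=0}^2\lambda_\pi(\vp^j)\lambda_{\pi'}(\vp^j)\Big)^2=\sum_{j=0}^4c_{\vp,j}\lambda_{\pi'}(\vp^j).$$
The Hecke eigenvalues are real, so $\mathcal{A}_\vp\geq0$, and $\mathcal{A}_\vp(\pi)=1$. The Hecke relations give $c_{\vp,0}=1/b_\vp\leq4/7$ and $|c_{\vp,j}|\leq3$. Proposition \ref{prop:twisted} applies to every $\fn\mid\fl^4$. With \eqref{eq:mu} it yields
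\begin{align*}
L(\tfrac12,\pi)^3&\prec\int\prod_{\vp\mid\fl}\mathcal{A}_\vp\,\ud\mu\\
&\prec\Nr(\fq)^2\Big\{\prod_{\vp\mid\fl}\Big(\frac47+O(\Nr(\vp)^{-1/2})\Big)+\Nr(\fl)^{64}C^{\omega(\fq_2)}2^{-\omega(\fq_1)/2}\Big\}.
\end{align*}
A factor of the last product exceeds $2/3$ only if $\Nr(\vp)=O(1)$. There are $O(d)$ such primes, so the product is $\prec(2/3)^{\omega(\fl)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Fixed}]
Here constants may depend on $\bF$, and $\cE\ll(\log\Nr(\fq))^d$. Let $\fq_2$ be the large prime factor, so that $\Nr(\fq_2)\geq\Nr(\fq_1)^{17}$. Put $X=2^{\omega(\fq_1)/122}$. If $X$ is bounded, we use Proposition \ref{prop:twisted} with $\fn=\vo$.

Otherwise, the set $\mathcal{P}$ of primes $\vp\nmid\fq\fD$ with norm in $[X/2,X]$ has $\gg X/\log X$ elements. For each of them choose $j_\vp\in\{1,2\}$ with $|\lambda_\pi(\vp^{j_\vp})|\geq1/2$, and put
$$\mathcal{A}(\pi')=\Big(\frac1{|\mathcal{P}|}\sum_{\vp\in\mathcal{P}}\frac{\lambda_{\pi'}(\vp^{j_\vp})}{\lambda_\pi(\vp^{j_\vp})}\Big)^2.$$
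This involves only ideals $\fn$ of norm at most $X^4$. As $X^{32}\leq\Nr(\fq_1)$, Proposition \ref{prop:twisted} applies to them. We get
$$L(\tfrac12,\pi)^3\prec\int\mathcal{A}\,\ud\mu\prec\Nr(\fq)^2\Big(\frac1{|\mathcal{P}|}+\frac1X+X^{60}\cdot X^{-61}\Big)\ll\Nr(\fq)^2\frac{\log X}{X},$$
and the theorem follows.
\end{proof}

\subsection{Construction of the tower}
We use the Golod--Shafarevich criterion in the following form; see \cite{Sc86} and \cite[\S5]{TV02}. Let $\bF_0$ be a real quadratic field and $\Sigma$ a finite set of its prime ideals. Suppose that the quotient of the class group by the classes of $\Sigma$ has $2$-rank at least $2+2\sqrt{|\Sigma|+3}$. Then $\bF_0$ has an infinite, totally real, unramified pro-$2$ extension in which all primes of $\Sigma$ split completely.

\begin{proof}[Proof of Theorem \ref{Main}]
Let $n$ be an integer, large in terms of $k$. Let $m$ be the product of the first $4n^2$ primes congruent to $1$ modulo $20$, so that $\log m\ll n^2\log n$. An odd prime congruent to $2$ modulo $5$ is inert in exactly one of $\Q(\sqrt m)$ and $\Q(\sqrt{5m})$. So in one of these fields, which we call $\bF_0$, at least $2n^4$ of the first $4n^4$ such primes are inert. Let $q_1$ be a product of $n^4$ of them, and $l$ a product of $n^3$ others. Then
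$$\log q_1\asymp n^4\log n,\qquad\log l\ll n^3\log n.$$

Let $\Sigma$ be the set of primes of $\bF_0$ dividing $q_1l$. They are inert, hence principal. By genus theory the class group of $\bF_0$ has $2$-rank at least $4n^2-2$, and this exceeds $2+2\sqrt{2n^4+3}$. The criterion therefore provides an infinite tower $\bF_0\subsetneq\bF_1\subsetneq\cdots$ of totally real fields, unramified over $\bF_0$, in which $\Sigma$ splits completely.

Choose a prime $q_2$ between $(q_1l)^{32}$ and $2(q_1l)^{32}$, and put $q=q_1q_2$. Since $q_2>5m$, all prime factors of $ql$ are odd and unramified in the tower. Let $\bF=\bF_j$ have degree $d$, and take $\fq_1=q_1\vo$, $\fq_2=q_2\vo$ and $\fl=l\vo$. The hypotheses of Theorem \ref{MainBis} hold. We have
$$\omega(\fq_1)=\tfrac12n^4d,\qquad\omega(\fl)=\tfrac12n^3d,\qquad\omega(\fq_2)\leq d,\qquad\log\Nr(\fl)\ll dn^3\log n.$$
Also $D\leq(5m)^{d/2}$ and $\eps^{-1}=4+\log q$, whence $\log\cE\ll dn^2\log n$. Theorem \ref{MainBis} now gives
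$$\frac{L(\frac12,\pi)^3}{\Nr(\fN)^{1/2}}\leq e^{O(dn^2\log n)}\Big\{(\tfrac23)^{n^3d/2}+e^{O(dn^3\log n)}2^{-n^4d/4}\Big\}.$$
The implied constants depend only on $k$, and $\frac12\log\frac32>\frac16$. So we can fix $n$ such that the right-hand side is at most $e^{-n^3d/6}$ for every $j$. As $\Nr(\fN)=q^{4d}$, the theorem holds with $\delta=n^3/(72\log q)$.
\end{proof}

\end{document}
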